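# Every $K_4$-free graph is an induced subgraph of a common graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jagger, Šťovíček and Thomason proved that no graph containing $K_4$ is common. We prove that $K_4$ is the only such obstruction: every $K_4$-free graph is an induced subgraph of a common graph. The common graph can be chosen with the same girth, the same chromatic number and arbitrarily high connectivity. This answers a question of Ko and Lee. For three or more colours, the only obstruction is the triangle. We also construct strongly common graphs of every chromatic number and prove that every $K_4$-free graph belongs to a common pair, settling two questions and a conjecture of Behague, Morrison and Noel.

## 1. Introduction

A *kernel* is a bounded symmetric measurable function on $[0,1]^2$. A *graphon* is a kernel with values in $[0,1]$. For a graph $F$ and a kernel $W$, put
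$$W^F(x)=\prod_{uv\in E(F)}W(x_u,x_v),\qquad t(F,W)=\int_{[0,1]^{V(F)}}W^F .$$
A *$k$-colouring* is a tuple $(W_1,\dots,W_k)$ of graphons with sum $1$. A graph $G$ is *$k$-common* if every $k$-colouring satisfies
$$\sum_{i=1}^k t(G,W_i)\ge k^{1-e(G)}. \tag{1}$$
Equivalently, the random $k$-edge-colouring of $K_n$ asymptotically minimises the number of monochromatic copies of $G$. *Common* means $2$-common.

Two variants were introduced in [1]. A graph $G$ is *strongly common* if, for every graphon $W$,
$$t(G,W)+t(G,1-W)\ge p^{e(G)}+(1-p)^{e(G)},\qquad\text{where }p=t(K_2,W). \tag{2}$$
For a fixed $p\in(0,1)$, a pair $(H,G)$ is *$(p,1-p)$-common* if, for every graphon $W$,
$$\frac{t(H,W)}{e(H)p^{e(H)-1}}+\frac{t(G,1-W)}{e(G)(1-p)^{e(G)-1}}\ge\frac p{e(H)}+\frac{1-p}{e(G)}. \tag{3}$$

### Previous results

No graph containing $K_4$ is common [10]. For $k\ge3$, no graph containing a triangle is $k$-common [4], and more generally no graph of odd girth is [13].

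The first $4$-chromatic common graph was found by Hatami, Hladký, Král', Norine and Razborov [9]. Grzesik, Lee, Lidický and Volec [8] found further examples and several tripartite families.

The strongest general result is due to Král', Volec and Wei [14]. They embedded every graph *of sufficiently large girth* in a common graph, and obtained connected $k$-common graphs of every chromatic number. Their construction attaches a large complete bipartite graph by a path.

Ko and Lee [12] then obtained highly connected common graphs of large chromatic number. Both constructions create $4$-cycles. Ko and Lee asked whether girth, chromatic number and connectivity can all be large at once [12, Question 3.1].

Odd cycles are strongly common [1, 11], and no other graph of odd girth is [3, 17]. Behague, Morrison and Noel asked whether any other non-bipartite graph is strongly common, and whether strongly common graphs can have arbitrary chromatic number [2, Section 8]. They also conjectured that every $K_4$-free graph belongs to a $(p,1-p)$-common pair for some $p$ [1, Conjecture 1.12].

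### New results

**Theorem 1.** *Let $g\ge3$, $\kappa\ge1$ and $k\ge2$. Let $H$ be a $K_4$-free graph with at least one edge and no cycle shorter than $g$. Then $H$ is an induced subgraph of a $\kappa$-connected common graph $G$ with $\chi(G)=\chi(H)$ and no cycle shorter than $g$. If $g$ is even, $G$ can be chosen to be also $k$-common and strongly common.*

The parity condition cannot be dropped, by [13, 17]. Together with [4, 10], the theorem gives a complete characterisation.

**Corollary 2.** *A graph is an (induced) subgraph of a common graph if and only if it is $K_4$-free. For $k\ge3$, a graph is an (induced) subgraph of a $k$-common graph if and only if it is triangle-free.*

Applying Theorem 1 to graphs of large girth and prescribed chromatic number [5] answers the question of Ko and Lee and both questions on strongly common graphs.

**Corollary 3.** *For all $\ell,k\ge2$ and all $\kappa,g$, there is an $\ell$-chromatic $\kappa$-connected graph of girth at least $g$ that is common, $k$-common and strongly common.*

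The same tools prove the conjecture on pairs.

**Theorem 4.** *For every $K_4$-free graph $H$ with at least one edge, there are $p\in(0,1)$ and a graph $G$ such that $(H,G)$ is $(p,1-p)$-common.*

We make no attempt to bound the size of $G$.

### Method

We start from the approach of [8]: glue copies of a graph so that a counting inequality holds in each colour separately, and let a surplus from the glued pieces pay for an attached part that would otherwise destroy commonality. In [8] the attached part is a tree. Here it is an arbitrary $K_4$-free graph. We bound its cost by extending the key inequality $|t(K_3^+,U)|\le\sqrt{t(K_{1,2},U)\,t(C_4,U)}$ of [8], where $K_3^+$ is a triangle with a pendant edge and $|U|\le 1$.

Our estimates for signed kernels also follow ideas of Lovász [15]; see also [7]. Attaching a bipartite graph, and treating nearly random colourings separately, comes from [13, 14]. Iterated books were used in [12].

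There are two further ingredients. Books can be iterated until *every* vertex has been glued, without creating short cycles (Section 2). This operation turns every *locally* common graph into a common one (Section 3).

### Standard facts

The cut norm is $\|U\|_\square=\sup_{S,T}|\int_{S\times T}U|$. A *box* is a product $S=\prod_{v\in V(F)}S_v$ of measurable subsets of $[0,1]$, and $|S|$ is its measure.

**(F1)** For graphons $W,W'$ and any box $S$, we have $|\int_S(W^F-W'^F)|\le e(F)\|W-W'\|_\square$. This follows by changing one edge at a time.

**(F2)** The space of $k$-colourings is compact in the cut distance $\inf_\phi\max_i\|W_i-(W_i')^\phi\|_\square$, where $\phi$ ranges over measure-preserving relabellings of $[0,1]$. See [16, Theorem 9.23] for $k=2$ and [6, Theorem 4.3] in general. Topological terms below refer to this distance.

**(F3)** If $|U|\le K$ and the integral operator $U$ has eigenvalues $\lambda_j$, then $t(C_{2r},U)=\sum_j\lambda_j^{2r}$ for $r\ge2$. Also $\|U\|_{\rm op}^4\le t(C_4,U)\le4K^3\|U\|_\square$. See [16, (7.22) and Lemma 8.12].

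**(F4)** If $Z$ is a $\{0,1\}$-valued graphon, repeated use of Jensen's inequality gives $t(K_{n,n},Z)\ge t(K_2,Z)^{n^2}$ and $t(K_{n,n,n},Z)\ge t(K_3,Z)^{n^3}$.

## 2. Iterated books without short cycles

Let $F$ be a graph with at least one edge, and let $q\ge2$ and $D>v(F)$ be integers. We construct graphs $G_t$ with sets $L_t$ of *live* vertices. Start with $G_0=F$ and $L_0=V(F)$. While $L_t\neq\emptyset$, do the following.

1. Choose an inclusion-maximal set $I_t\subseteq L_t$ whose vertices have pairwise distance at least $D$ in $G_t$.
2. Form $G_{t+1}$ from $q$ copies of $G_t$, the *pages*, by identifying the $q$ copies of each vertex of $I_t$. The resulting set, still denoted $I_t$, is the *spine*.
3. Let $L_{t+1}$ consist of all copies of vertices of $L_t\setminus I_t$.

Folding all pages onto one is a homomorphism. Hence distances between vertices of one page are the same in $G_{t+1}$ as in $G_t$.

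**Lemma 5.** *The process terminates.*

*Proof.* The *profile* of $u\in L_t$ is $(n_1,\dots,n_{D-1})$, where $n_i$ counts the vertices of $L_t$ at distance exactly $i$ from $u$.

Let $u'\in L_{t+1}$ be a copy of $u\in L_t\setminus I_t$, and let $j$ be the distance from $u$ to $I_t$. By maximality, $1\le j\le D-1$. Every vertex outside the page of $u'$ has distance more than $j$ from $u'$. So $u'$ and $u$ have the same $n_i$ for $i<j$. The value $n_j$ is strictly smaller for $u'$, because the vertices of $I_t$ are no longer live.

Thus the lexicographically largest profile strictly decreases at each step. The lexicographic order on $\mathbb Z_{\ge0}^{D-1}$ is a well-order, so the process stops. ∎

Call the final graph $G=G_T$ a *$q$-pile* of $F$, and write $N=q^T\ge q$. It is the union of $N$ edge-disjoint induced copies of $F$, so $e(G)=Ne(F)$. Folding gives a homomorphism $\pi:G\to F$, so $\chi(G)=\chi(F)$.

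**Lemma 6.** *Let $G$ be a $q$-pile of $F$.*

*(a) Every cycle of $G$ shorter than $2D$ lies in a copy of $F$.*

*(b) For every kernel $W\ge0$ and every box $S$ of positive measure,*
$$t(G,W)\ge|S|^{N/q}\Big(\frac1{|S|}\int_SW^F\Big)^N.$$
*In particular, $t(G,W)\ge t(F,W)^N$.*

*(c) If $F$ is connected, then $G$ is $(q-1)$-connected.*

*Proof.* (a) A cycle of $G_{t+1}$ that lies in no page contains two spine vertices, and so has length at least $2D$. Now use induction.

(b) Let $Z_t$ be the expectation of $W^{G_t}$ when the variables are independent and each copy of $v\in V(F)$ is uniform on $S_v$. The set $I_t$ spans no edge. Conditioning on its variables and applying Jensen's inequality gives $Z_{t+1}\ge Z_t^q$. Hence $Z_T\ge Z_0^N$.

At every stage, a live vertex lies in exactly one of the copies of $F$, and every other vertex lies in exactly $q$. Therefore $|\pi^{-1}(v)|=N/q$ for every $v$, and $t(G,W)\ge|S|^{N/q}Z_T$.

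(c) Every $G_t$ is connected. We first prove a claim.

*Claim. Let $t<T$, and let $X\subsetneq I_t$ with $|X|\le q-2$. Then $I_t\setminus X$ lies in one component of $G_t-X$. If $L_t\ne I_t$, this component meets $L_t\setminus I_t$.*

For $t=0$ we have $|I_0|=1$, so $X=\emptyset$ and the claim is clear. Let $t\ge1$. The set $X$ consists of live vertices, so it misses the spine $I_{t-1}$. Hence two pages of $G_t$ miss $X$. Their union is connected and contains $I_{t-1}$. Let $Y$ be the component of $G_t-X$ containing this union.

Each $w\in I_t\setminus X$ is joined to $I_{t-1}$ by a path of length less than $D$, by maximality of $I_{t-1}$. This path contains no other vertex of $I_t$, so it avoids $X$. Thus $w\in Y$.

If $L_t\ne I_t$, then some two vertices of $L_t$ have distance less than $D$. Permuting the pages is an automorphism preserving $L_t$, so there is such a pair in our two pages. At least one vertex of this pair is outside $I_t$. This proves the claim.

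We now show by induction that, for $t<T$ and any $X\subseteq V(G_t)$ with $|X|\le q-2$, every component of $G_t-X$ contains a live vertex. This is trivial for $t=0$. Assume it for some $t<T$. Let $Y$ be a component of $G_{t+1}-X$, where $|X|\le q-2$.

- Suppose $Y$ misses the spine. Then $Y$ is a component of $P-X$ for some page $P$. By induction it contains a copy of a vertex of $L_t$. This vertex is off the spine, so it lies in $L_{t+1}$.
- Suppose $Y$ meets the spine. Choose a page with no vertex of $X$ off the spine, and apply the Claim there to $X\cap I_t$. It shows that $Y\supseteq I_t\setminus X$, and that $Y$ meets $L_{t+1}$ if $L_{t+1}\ne\emptyset$.

If $t+1<T$, this completes the induction step. If $t+1=T$, then $L_T=\emptyset$ excludes the first case, and the second case shows that $G-X$ has only one component. Since $G$ has more than $q$ vertices, (c) follows. ∎

## 3. From local to global

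Fix a graph $F$ with $e\ge1$ edges. Fix continuous functions $\theta_1,\dots,\theta_k$ from the space of $k$-colourings to $(0,1]$. Call a colouring *rich* if $\operatorname{ess\,sup}W_i^F>\theta_i^{\,e}$ for some $i$.

**Lemma 7.** *The rich colourings form an open set. For every closed set $\mathcal K$ of rich colourings there are $\eta>0$ and $q_0$ with the following property. If $G$ is a $q$-pile of $F$ with $q\ge q_0$, then every colouring in $\mathcal K$ has a colour $i$ with*
$$t(G,W_i)\ge(1+\eta)^N\theta_i^{\,e(G)}.$$

*Proof.* Let $\Phi=\max_i\sup_S\int_S(W_i^F-\theta_i^e)$, where $S$ ranges over boxes. By (F1), $\Phi$ is continuous. By Lebesgue's differentiation theorem, $\Phi>0$ exactly on the rich colourings. This proves openness.

By (F2), there is $\zeta>0$ with $\Phi>\zeta$ on $\mathcal K$. Given a colouring in $\mathcal K$, choose $i$ and $S$ with $\int_S(W_i^F-\theta_i^e)>\zeta$. Then $|S|\ge\zeta$, and the mean of $W_i^F$ on $S$ is at least $(1+\zeta)\theta_i^e$. Lemma 6(b) gives
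$$t(G,W_i)\ge\big(\zeta^{1/q}(1+\zeta)\big)^N\theta_i^{eN}.$$
Take $\eta=\zeta/2$ and $q_0$ large. ∎

To verify richness we use the following consequence of (F4).

**Observation 8.** *Suppose a colouring is not rich, and $W_i\ge w$ on a set of positive measure. Then for every $n$ there are distinct points $x_1,\dots,x_n,y_1,\dots,y_n$ such that:*

- *$W_i(x_\alpha,y_\beta)\ge w$ for all $\alpha,\beta$;*
- *every injective placement of $V(F)$ on these points has $W_j^F\le\theta_j^e$ for every colour $j$.*

Indeed, the first condition holds on a set of tuples of positive measure, and the second holds almost everywhere.

Say that $F$ is *locally $k$-common* if there is $\varepsilon>0$ such that (1) holds for $F$ whenever $\max_i\|W_i-1/k\|_\square<\varepsilon$.

**Theorem 9.** *If $F$ is locally $k$-common and $q$ is sufficiently large, then every $q$-pile of $F$ is $k$-common.*

*Proof.* Take all $\theta_i=1/k$. We claim that every colouring not almost everywhere equal to $(1/k,\dots,1/k)$ is rich. Suppose one is not. Apply Observation 8 with a suitable colour $i$, some $w>1/k$, and $n$ large.

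Label each pair $x_\alpha x_\beta$ with a colour $j$ such that $W_j(x_\alpha,x_\beta)>1/k$. If there is no such colour, all $k$ values equal $1/k$, and we use the label $0$. By Ramsey's theorem, some $v(F)$ of the points $x_\alpha$ span only one label. Place $F$ on them.

If the label is $j\ne0$, then $W_j^F>k^{-e}$. If it is $0$, moving one non-isolated vertex of $F$ to $y_1$ gives $W_i^F>k^{-e}$. Both are contradictions, which proves the claim.

Now let $G$ be a $q$-pile. On the closed set where $\max_i\|W_i-1/k\|_\square\ge\varepsilon$, Lemma 7 gives (1) once $q\ge q_0$ and $(1+\eta)^q\ge k$. For all other colourings, Lemma 6(b) and convexity give
$$\sum_it(G,W_i)\ge k\Big(\frac1k\sum_it(F,W_i)\Big)^N\ge k^{1-eN}.\qquad∎$$

## 4. Near the random colouring

Fix $r\ge2$ and $K\ge1$. Call a graph *admissible* if it is $K_4$-free and has no cycle shorter than $2r-1$. Let $c(Q)$ be the number of cycles of length $2r-1$ in a graph $Q$.

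In this section $U$ is a kernel with $-1\le U\le K$ and operator norm $\lambda\le1/2$. By (F3), $\lambda$ is small whenever $\|U\|_\square$ is small. Put
$$d(x)=\int U(x,y)\,dy,\qquad m=\int d,\qquad a=\int d^2,$$
$$b=t(C_{2r},U),\qquad \tau=t(C_{2r-1},U),\qquad s=a+b.$$
Implied constants may depend on $r$, $K$ and the graphs involved, but never on $U$. We have $m^2\le a\le\lambda^2$ and $0\le b\le K^2\lambda^2$. In particular, $s^{3/2}=O(\lambda s)$.

For $z\in V(Q)$, the *rooted density* $t_z(Q,U)$ is the function of $x_z$ obtained by integrating $U^Q$ over all other variables. We use the expansion
$$t(Q,1+U)=\sum_{J\subseteq E(Q)}t(J,U) \tag{4}$$
and its rooted version. An edge set $J$ is regarded as a graph without isolated vertices, except possibly the root.

**Lemma 10.** *Let $J$ be a nonempty edge set of an admissible graph.*

*(a) $\|t_z(J,U)\|_2=O(\sqrt s)$ for every root $z$. Also, $\tau=O(\sqrt b)$.*

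*(b) If $J$ is a forest with at least two edges, then $t(J,U)=O(a)$.*

*(c) If $J$ contains a cycle and $J\not\cong C_{2r-1}$, then $t(J,U)=O(\sqrt{bs})$.*

*Proof.* A *leaf arm* is a set consisting of one vertex of degree one. A *path arm* is the set of interior vertices of a path $v_0v_1\dots v_r$. For an arm $A$, take the product of $U$ over all edges meeting $A$ and integrate out the variables of $A$. Call the result $f_A$.

For a leaf arm, $\|f_A\|_2=\sqrt a$.

For a path arm, the girth condition shows that the path has no chord other than possibly $v_0v_r$. Fix all variables outside the path. As a function of $(x_{v_0},x_{v_r})$, $f_A$ is the integral kernel of
$$UD_1UD_2\cdots D_{r-1}U,$$
where the $D_j$ are multiplication operators of norm $O(1)$. By Hölder's inequality for Schatten norms, its Hilbert–Schmidt norm is $O(\|U\|_{S_{2r}}^r)$, which is $O(\sqrt b)$ by (F3). Hence $\|f_A\|_2=O(\sqrt b)$.

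A nonempty forest has at least two leaves. Every cycle has length at least $2r-1\ge r+1$, so it contains a path arm avoiding any prescribed vertex. Thus $J$ has an arm $A$ avoiding $z$. Integrating over $A$ first and bounding the remaining factors gives $\|t_z(J,U)\|_2=O(\|f_A\|_2)$. This proves both parts of (a).

If $A,A'$ are disjoint arms with no edge between them, then Cauchy–Schwarz gives
$$|t(J,U)|=O\Big(\int|f_Af_{A'}|\Big)=O(\|f_A\|_2\|f_{A'}\|_2).$$
For (b), take two non-adjacent leaves. For (c), we need such a pair that includes a path arm.

If $J$ is disconnected, take a path arm on a cycle and any arm in another component. If $J$ has a leaf, take that leaf and a path arm on a cycle avoiding the leaf's neighbour.

So suppose $J$ is connected with minimum degree at least two. It suffices to find an induced path $v_1\dots v_{2r-1}$. Given one, choose a neighbour $v_0\ne v_2$ of $v_1$ and a neighbour $v_{2r}\ne v_{2r-2}$ of $v_{2r-1}$. By the girth condition, $v_0\dots v_r$ and $v_r\dots v_{2r}$ are paths. Their interiors are the required arms. We find the induced path as follows.

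- If $r=2$, then $J$ is not complete, since it is $K_4$-free and is not a triangle. So it has an induced three-vertex path.
- If $J$ is a cycle, it has length at least $2r$, so the path exists.
- Otherwise $r\ge3$ and some vertex has degree at least three. A non-backtracking walk gives a path $v_1\dots v_{2r-2}$ ending at this vertex. It extends to a path on $2r-1$ vertices in at least two ways. In each extension, the only possible chord joins the two ends. If both extensions had this chord, $J$ would contain a $4$-cycle. So one of them is induced. ∎

By (4) and Lemma 10, every admissible graph $Q$ satisfies
$$t(Q,1+U)=1+e(Q)m+c(Q)\tau+O(s),\qquad\|t_z(Q,1+U)-1\|_2=O(\sqrt s). \tag{5}$$
We next produce a surplus that outweighs the error $O(s)$.

**Lemma 11.** *Let $Q$ have $v$ vertices and $e$ edges. The forests $J$, including the empty one, contribute to (4) at least*
$$1+em+\binom e2m^2+(2e-v)(a-m^2)-O(\lambda s).$$

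*Proof.* The empty set and the single edges contribute $1+em$. Each two-edge matching contributes $m^2$.

The stars with at least two edges centred at a vertex of degree $n$ contribute $\int(1+d)^n-1-nm$. Write $1+d=(1+m)(1+w)$. Then $w\ge-1$, $\int w=0$ and $\int w^2=(a-m^2)/(1+m)^2$. By induction on $n$, we have $(1+w)^n\ge1+nw+(n-1)w^2$ for $w\ge -1$. So these stars contribute at least
$$\binom n2m^2+(n-1)(a-m^2)-O(\lambda s).$$
Summing over the vertices and adding the matchings gives the stated main terms.

Every other forest has two vertex-disjoint pendant edges and a third edge $\alpha\beta$. Integrating out the two leaves produces two factors $d$, in distinct variables. Fix all remaining variables except $x_\alpha,x_\beta$ and apply $|\langle\varphi,U\psi\rangle|\le\lambda\|\varphi\|_2\|\psi\|_2$. Then integrate over the fixed variables. Each factor $d$ contributes $\|d\|_2$ or $\|d\|_1\le\|d\|_2$. Hence $t(J,U)=O(\lambda a)$. ∎

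Let $\omega$ be the rooted density of $C_{2r}$ in $U$. Since $\omega(x)=\|U^{r-1}U(x,\cdot)\|_2^2$, where $U^{r-1}$ is an operator power, we have $0\le\omega\le K^2\lambda^2$. Also $\int\omega=b$. Therefore
$$\int\omega|d|\le K\lambda\sqrt{ab}=O(\lambda s). \tag{6}$$

Let $H$ be admissible and fix $z\in V(H)$. Let $R_M$ consist of $M$ cycles of length $2r$ that share one vertex $y$ and are otherwise disjoint. Let $R_M^+$ be $R_M$ with a pendant edge $yz$. Let $F_M$ be the union of $H$ and $R_M^+$, sharing only $z$.

**Proposition 12.** *There is $C=C(H,r,K)$ such that, for every $M\ge1$ and all $U$ with $\|U\|_\square$ sufficiently small in terms of $H,r,K,M$,*
$$t(F_M,1+U)\ge1+e(F_M)m+c(H)\tau+(M-C)s.$$

*Proof.* We write $O_M$ when the constant may depend on $M$.

First apply (4) to $R_M^+$. Each of its $M$ cycles contributes $b$. Suppose $J$ consists of one of these cycles and a nonempty set $J'$ of further edges. Then $t(J,U)=\int\omega\,t_y(J',U)$.

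- If $J'$ has an edge not containing $y$, apply the operator norm bound to that edge. This gives $t_y(J',U)=O_M(\lambda)$ pointwise, so $t(J,U)=O_M(\lambda b)$.
- Otherwise $t_y(J',U)$ is a positive power of $d$, and $t(J,U)=O_M(\lambda s)$ by (6).

For $R_M^+$ we have $2e-v\ge M$ and $\binom e2\ge M^2+M$. Lemma 11 now yields
$$t(R_M^+,1+U)\ge1+e(R_M^+)m+Ms+M^2m^2-O_M(\lambda s). \tag{7}$$

Put $h=t_z(H,1+U)-1$ and $f=t_y(R_M,1+U)-1$. Expanding along the edge $zy$ gives
$$t(F_M,1+U)=t(R_M^+,1+U)+\int h+\langle h,d\rangle+\langle h,Uf\rangle+\int h\int f. \tag{8}$$
By (5), there is $C_0$, independent of $M$, such that
$$\int h\ge e(H)m+c(H)\tau-C_0s,\qquad\|h\|_2\le C_0\sqrt s.$$
Also by (5), $\int f=2rMm+O_M(s)$ and $\|f\|_2=O_M(\sqrt s)$. It follows that $|\langle h,d\rangle|\le C_0s$, that $\langle h,Uf\rangle=O_M(\lambda s)$, and that
$$\Big|\int h\int f\Big|\le2rC_0M|m|\sqrt s+O_M(\lambda s)\le M^2m^2+r^2C_0^2s+O_M(\lambda s).$$
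Substitute these bounds and (7) into (8). The terms $M^2m^2$ cancel. For small $\lambda$ the total error $O_M(\lambda s)$ is at most $s$, so $C=2C_0+r^2C_0^2+1$ works. ∎

## 5. Proof of Theorem 1

We may assume $H$ is connected. Otherwise, add a vertex adjacent to one vertex of each component; this creates no cycle and preserves the chromatic number.

Put $r=\lceil g/2\rceil$, so that $H$ is admissible. Let $F=F_M$, and let $G$ be a $q$-pile of $F$ with $D>\max\{v(F),g\}$. We choose first $M$ and then $q>\kappa$ sufficiently large. Write $e=e(F)$.

By Section 2, $G$ is $\kappa$-connected, contains $H$ as an induced subgraph, has chromatic number $\chi(H)$, and has no cycle shorter than $g$.

### Commonality and $k$-commonality

Suppose that $k=2$ or that $g$ is even. Given a $k$-colouring, put $U_i=kW_i-1$. Then $-1\le U_i\le k-1$ and $\sum_iU_i=0$. In particular, $\sum_im(U_i)=0$.

We also have $\sum_ic(H)\tau(U_i)=0$. For $k=2$ this holds because $U_2=-U_1$ and $2r-1$ is odd. For even $g$ it holds because $c(H)=0$.

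Take $M\ge C(H,r,k-1)$. Summing Proposition 12 over the colours gives $\sum_it(F,kW_i)\ge k$ whenever all $\|U_i\|_\square$ are small. So $F$ is locally $k$-common. By Theorem 9, $G$ is $k$-common for all large $q$.

### Strong commonality

Let $g$ be even, and take $K=2$. We first need a neighbourhood that does not shrink as $M$ grows.

Apply (5) to $F_0$, which is $H$ with a pendant edge, and compare with Proposition 12. We obtain $M_0$ and $\varepsilon\in(0,1)$ such that
$$t(F_{M_0},1+U)\ge\max\{1+s,\ t(F_0,1+U)\}$$
whenever $m=0$ and $\|U\|_\square\le3\varepsilon$.

The sequence $t(F_M,1+U)$ has the form $\int\psi\varphi^M$ with $\psi,\varphi\ge0$, so it is convex in $M$. It is therefore nondecreasing from $M_0$ onwards. Hence
$$t(F_M,1+U)\ge1+s\qquad\text{if }M\ge M_0,\ \ m=0,\ \ -1\le U\le2,\ \ \|U\|_\square\le3\varepsilon. \tag{9}$$
Take $M\ge M_0$ so large that also $\varepsilon^{e(H)}(1+\varepsilon)^M>1$.

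Let $W$ be a graphon of density $p$. By symmetry, assume $p\ge1/2$. We prove (2) in three cases.

**Case 1: $\|W-p\|_\square\ge\varepsilon$.** We show that $(W,1-W)$ is rich for $\theta_1=\theta_2=\max\{p,1-p\}=p$.

Since $W-p$ has mean zero, $\int(W-p)_+\ge\varepsilon$. So $W\ge p+\varepsilon$ on a set of positive measure, and $1-p\ge\varepsilon$. Suppose the colouring is not rich, and apply Observation 8 with $w=p+\varepsilon$ and $n$ large.

No $v(F)$ of the points $x_\alpha$ can have $1-W>p$ on all pairs. By Ramsey's theorem, some $v(F)$ of them have $W\ge1-p\ge\varepsilon$ on all pairs. On these points, place $H$ and the side of the bipartite graph $R_M^+$ that contains $z$. Place the other side on the points $y_\beta$. Then
$$W^F\ge\varepsilon^{e(H)}(p+\varepsilon)^{e(R_M^+)}\ge\varepsilon^{e(H)}(1+\varepsilon)^Mp^e>p^e,$$
a contradiction.

The colourings in this case form a closed set. By Lemma 7, for large $q$ the left side of (2) is at least $2p^{e(G)}$, which suffices.

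**Case 2: $\|W-p\|_\square<\varepsilon$ and $p\le2/3$.** Inequality (9) applies to both $W/p-1$ and $(1-W)/(1-p)-1$. So $t(F,W)\ge p^e$ and $t(F,1-W)\ge(1-p)^e$. Lemma 6(b) gives (2).

**Case 3: $\|W-p\|_\square<\varepsilon$ and $p>2/3$.** Let $U=W/p-1$. By (9), $t(F,W)\ge p^e(1+s)$.

Expand $t(F,1-W)$ using $1-W=(1-p)-pU$. Since $m=0$ and $c(F)=0$, Lemma 10 gives $t(F,1-W)\ge(1-p)^e-C's$, with $C'$ independent of $W$ and $p$. Lemma 6(b) and the tangent line inequality for $x\mapsto x^N$ on $[0,\infty)$ now give
$$t(G,W)+t(G,1-W)\ge p^{eN}+(1-p)^{eN}+Ns\big(p^{eN}-C'(1-p)^{e(N-1)}\big).$$
The last bracket is at least $(2/3)^{eN}-C'3^{-e(N-1)}$. This is positive for large $q$, since $N\ge q$. ∎

## 6. Proof of Theorem 4

We may assume $H$ has no isolated vertices. We use Section 4 with $r=2$, so $c(\cdot)$ counts triangles. Write $e=e(H)$.

By Ramsey's theorem and sampling, there is $\sigma>0$ with $t(H,W)+t(K_3,1-W)\ge2\sigma$ for all graphons $W$. Choose a positive integer $\delta$ such that $p:=1/(\delta+1)\le\sigma$.

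Write $W=p(1-\delta U)$. Then $1-W=(1-p)(1+U)$ and $-1\le U\le1/\delta$. Inequality (3) becomes
$$\frac{t(H,1-\delta U)-1}{\delta e}+\frac{t(G,1+U)-1}{e(G)}\ge0. \tag{10}$$

**Step 1: colourings with few copies of $H$.** Suppose that $U$ is not almost everywhere zero and that $t(H,1-\delta U)\le1$. Then $\gamma:=\operatorname{ess\,sup}U>0$. We claim that there is a positive integer $L$, independent of $U$, such that
$$\text{the set }\{1+U\ge(1+\gamma)^{-L}\}\text{ has positive triangle density.} \tag{11}$$
Put $\gamma_0=1/(14e\delta)$.

Suppose first that $\gamma\le\gamma_0$. Expanding $1-\delta U=(1-\delta\gamma)+\delta(\gamma-U)$ into nonnegative terms gives
$$1\ge t(H,1-\delta U)\ge1-e\delta\gamma+\tfrac12e\delta\int(\gamma-U).$$
So $\int(\gamma-U)\le2\gamma$. By Markov's inequality, $U\ge-7\gamma$ on a set of measure at least $3/4$. Such a set has triangle density at least $1/4$. Since $1-7\gamma\ge(1+\gamma)^{-28}$, any $L\ge28$ works.

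Suppose next that $\gamma>\gamma_0$. Since $t(H,W)\le p^e\le\sigma$, we have $t(K_3,1-W)\ge\sigma$. So $\{1-W\ge\sigma/2\}$ has positive triangle density. As $1+U\ge1-W$, any $L$ with $(1+\gamma_0)^{-L}\le\sigma/2$ works. This proves (11).

**Step 2: the base graph.** Put $\beta=1/(L+2)$ and $\rho=\delta^2c(H)/e$. Choose a $3$-colourable graph $A$ without isolated vertices such that $c(A)/e(A)=\rho/\beta$. This ratio is rational, so a suitable disjoint union of edges and copies of a large $K_{l,l,l}$ will do.

Let $B=K_{2,n}$ with $n=4\Lambda+1$, where the positive integer $\Lambda$ is chosen below. Let $F$ be a disjoint union of copies of $A$ and $B$ in which exactly a fraction $\beta$ of the edges lie in the copies of $A$. We may take $e(F)$ as large as we wish.

For $U$ as in Step 1, (11) and (F4) give
$$\operatorname{ess\,sup}\,(1+U)^F\ge(1+\gamma)^{(1-\beta-L\beta)e(F)}>1. \tag{12}$$

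**Step 3: (10) holds with $F$ in place of $G$ when $\|U\|_\square$ is small.** Apply Lemmas 10 and 11 to the kernel $-\delta U$, which takes values in $[-1,\delta]$. This gives
$$\frac{t(H,1-\delta U)-1}{\delta e}\ge-m-\rho\tau-O(\sqrt{bs}+\lambda s). \tag{13}$$
The same lemmas, together with (5) and $\log(1+x)\ge x-x^2$ for small $x$, give
$$\frac{\log t(A,1+U)}{e(A)}\ge m+\frac\rho\beta\tau-O(\sqrt{bs}+m^2+\lambda s). \tag{14}$$
The constants in (13) and (14) do not depend on $\Lambda$ or $F$.

An edge set of $B$ that contains a cycle is a copy of $K_{2,j}$ with $j\ge2$, possibly with pendant edges at its two hubs. Without pendant edges, its density in $U$ is the integral of a square, and equals $b$ when $j=2$. With a pendant edge, its density is $O(\int\omega|d|)=O(\lambda s)$ by (6).

For $B$ we have $2e(B)-v(B)\ge2n$ and $\binom n2=2n\Lambda$. So Lemma 11 gives
$$t(B,1+U)\ge1+2nm+\binom{2n}2m^2+2n(a-m^2)+2n\Lambda b-O(\lambda s).$$
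Taking logarithms,
$$\frac{\log t(B,1+U)}{e(B)}\ge m+a+\Lambda b-\tfrac32m^2-O(\lambda s). \tag{15}$$

Let $X=\log t(F,1+U)$. By (5), $X=e(F)(m+\rho\tau)+O(s)$. Hence
$$t(F,1+U)-1=X+\tfrac12e(F)^2(m+\rho\tau)^2+O(\lambda s).$$
The quantity $X/e(F)$ is the average of the left sides of (14) and (15), with weights $\beta$ and $1-\beta\ge1/2$. Therefore
$$\frac{t(F,1+U)-1}{e(F)}\ge m+\rho\tau+\frac{a+\Lambda b}2+\frac{e(F)}2(m+\rho\tau)^2-C_1(\sqrt{bs}+m^2)-O(\lambda s),$$
where $C_1$ does not depend on $\Lambda$ or $F$.

We have $m^2\le2(m+\rho\tau)^2+2\rho^2\tau^2$ and $\tau^2=O(b)=O(\sqrt{bs})$. Require $e(F)\ge4C_1$ and add (13). The left side of (10), with $F$ in place of $G$, is then at least
$$\tfrac12(a+\Lambda b)-C_2\sqrt{bs}-O(\lambda s),$$
where $C_2$ does not depend on $\Lambda$ or $F$.

Now fix $\Lambda\ge1+2C_2^2$, and then fix $F$. Since $C_2\sqrt{bs}\le s/4+C_2^2b$, the last expression is at least $s/4-O(\lambda s)$. So it is nonnegative whenever $\|U\|_\square<\varepsilon$, for some $\varepsilon>0$.

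**Step 4: passing to a pile.** Let $G$ be a $q$-pile of $F$ with $q$ large. By Lemma 6(b) and Bernoulli's inequality,
$$t(G,1+U)-1\ge N\big(t(F,1+U)-1\big).$$
So Step 3 gives (10) when $\|U\|_\square<\varepsilon$.

Now consider the colourings $(W,1-W)$ with $\|U\|_\square\ge\varepsilon$, and take $\theta_1=1$ and $\theta_2=1-p$. Those that are not rich form a compact set. By (12), $t(H,1-\delta U)>1$ on this set. Hence there is $\xi>0$ such that every colouring with
$$\|U\|_\square\ge\varepsilon\qquad\text{and}\qquad t(H,1-\delta U)\le1+\xi$$
is rich.

Apply Lemma 7 to this closed set. The colour it provides must be the second, because $\theta_1=1$. So for large $q$,
$$t(G,1+U)\ge(1+\eta)^N\ge1+e(G).$$
The second term of (10) is then at least $1$, and the first is at least $-1$.

In the remaining case, $t(H,1-\delta U)>1+\xi$. The left side of (10) is then at least $\xi/(\delta e)-1/e(G)$, which is positive for large $q$. ∎

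## References

1. N. Behague, N. Morrison, J. A. Noel, *Common pairs of graphs*, arXiv:2208.02045.
2. N. Behague, N. Morrison, J. A. Noel, *Off-diagonal commonality of graphs via entropy*, arXiv:2307.03788.
3. H. Chen, J. Ma, *A property on monochromatic copies of graphs containing a triangle*, arXiv:2304.04601.
4. J. Cummings, M. Young, *Graphs containing triangles are not 3-common*, J. Comb. 2 (2011).
5. P. Erdős, *Graph theory and probability*, Canad. J. Math. 11 (1959).
6. V. Falgas-Ravry, R. Hancock, J. Strömberg, A. Uzzell, *Rectilinear approximation and volume estimates for hereditary bodies via [0,1]-decorated containers*, arXiv:2107.00550.
7. J. Fox, F. Wei, *On the local approach to Sidorenko's conjecture*, Electron. Notes Discrete Math. 61 (2017).
8. A. Grzesik, J. Lee, B. Lidický, J. Volec, *On tripartite common graphs*, arXiv:2012.02057.
9. H. Hatami, J. Hladký, D. Král', S. Norine, A. Razborov, *Non-three-colourable common graphs exist*, Combin. Probab. Comput. 21 (2012).
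10. C. Jagger, P. Šťovíček, A. Thomason, *Multiplicities of subgraphs*, Combinatorica 16 (1996).
11. J. S. Kim, J. Lee, *Extended commonality of paths and cycles via Schur convexity*, J. Combin. Theory Ser. B 166 (2024).
12. S. Ko, J. Lee, *Common graphs with arbitrary connectivity and chromatic number*, arXiv:2207.09427.
13. D. Král', J. A. Noel, S. Norin, J. Volec, F. Wei, *Non-bipartite k-common graphs*, Combinatorica 42 (2022).
14. D. Král', J. Volec, F. Wei, *Common graphs with arbitrary chromatic number*, Compos. Math. 161 (2025).
15. L. Lovász, *Subgraph densities in signed graphons and the local Simonovits–Sidorenko conjecture*, Electron. J. Combin. 18 (2011).
16. L. Lovász, *Large Networks and Graph Limits*, AMS Colloquium Publications 60, 2012.
17. L. Versteegen, *Strongly common graphs with odd girth are cycles*, arXiv:2305.10903.
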